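\documentclass[reqno,oneside,12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{times}
\usepackage{amssymb,enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\def\R{\mathbf{R}}
\def\Z{\mathbf{Z}}
\def\Hyp{\mathbf{H}}
\def\E{\mathbf{E}}
\def\F{{\mathsf{F}}}
\def\Aut{{\mathsf{Aut}}}
\def\Out{{\mathsf{Out}}}
\def\Hom{{\mathsf{Hom}}}
\def\Mod{{\mathsf{Mod}}}
\def\Prob{{\mathsf{Prob}}}
\def\SL{{\mathsf{SL}}}
\def\PSL{{\mathsf{PSL}}}
\def\PGL{{\mathsf{PGL}}}
\def\SO{{\mathsf{SO}}}
\def\SU{{\mathsf{SU}}}
\def\UU{{\mathsf{U}}}
\def\Ad{{\mathrm{Ad}}}
\def\tr{{\mathsf{tr}}}
\def\Id{{\mathrm{Id}}}
\def\g{{\mathfrak{g}}}
\def\Ent{{\mathrm{Ent}}}
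\def\cP{{\mathcal{P}}}
\def\cQ{{\mathcal{Q}}}
\def\cI{{\mathcal{I}}}
\def\cX{{\mathcal{X}}}
\def\cT{{\mathcal{T}}}

\numberwithin{equation}{section}

\begin{document}

\setlength{\baselineskip}{0.56cm}

\title[Stiffness on compact character varieties]
{Stiffness of mapping class groups acting on representations into a compact group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Sigma$ be a surface of finite type. We construct a random walk on its mapping class group whose
stationary measures, on the character variety of any compact Lie group, are all invariant. The genus is arbitrary.
We also extend the $\SL_2(\R)$-invariance theorem of Eskin and Mirzakhani to translation surfaces carrying a flat bundle,
and prove a similar statement for the monodromy of algebraic families.
The proofs combine Hodge theory with a convexity property of entropy.

\vspace{0.15cm}

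\noindent{\sc{R\'esum\'e.}} Soit $\Sigma$ une surface de type fini. Nous construisons une marche al\'eatoire sur son groupe modulaire
dont toutes les mesures stationnaires, sur la vari\'et\'e des caract\`eres de tout groupe de Lie compact, sont invariantes.
La preuve associe la th\'eorie de Hodge \`a une propri\'et\'e de convexit\'e de l'entropie.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Stationary measures}
Let $\pi$ be a finitely presented group and $G$ a compact Lie group, possibly disconnected. The character variety
\[
\chi(\pi;G)=\Hom(\pi;G)/G
\]
is a compact space, on which $\Out(\pi)$ acts by $\varphi[\rho]=[\rho\circ\varphi^{-1}]$.
Our main example is the fundamental group of an oriented surface $\Sigma$ of finite type and negative Euler characteristic.
We write $\Mod(\Sigma)\subset\Out(\pi)$ for the group of mapping classes that preserve the orientation and fix each puncture.

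Let $\nu$ be a probability measure on a group $\Gamma$ acting on a space $X$. A probability measure $\mu$ on $X$ is
{\bf{$\nu$-stationary}} if $\mu=\int\gamma_*\mu\,d\nu(\gamma)$. These are the measures that describe the long-term statistics of random orbits.
Following Furstenberg~\cite{Fu98}, the action is {\bf{$\nu$-stiff}} if all of them are $\Gamma$-invariant, and {\bf{stiff}} if this holds for some $\nu$
whose support generates $\Gamma$.

Cantat, Dupont and Martin-Baillon~\cite{CDM26} classified the orbit closures and the invariant measures of $\Aut(\F_n)$ on $\Hom(\F_n;G)$ for large $n$.
They point out two further problems: to treat stationary measures, and to pass from free groups to surface groups.
We solve the stiffness problem for surface groups.

\subsection{Stiffness}

\begin{mthm}\label{thm:A}
For every surface $\Sigma$ as above, there is a probability measure $\nu$ on $\Mod(\Sigma)$, with full support, that has the following property.
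For every compact Lie group $G$, every $\nu$-stationary probability measure on $\chi(\pi_1(\Sigma);G)$ is $\Mod(\Sigma)$-invariant.
\end{mthm}

The measure $\nu$ is a discretization of the Brownian motion on an algebraic curve in the moduli space, and it does not depend on $G$.
One consequence makes no reference to random walks: {\emph{every orbit closure of $\Mod(\Sigma)$ in $\chi(\pi_1(\Sigma);G)$ carries an invariant probability measure}}
(Corollary~\ref{cor:closed}). No relation between the genus and $G$ is assumed. This matters because, when $G$ is large compared to the genus,
there are invariant subsets that do not come from subgroups of $G$, such as the finite orbits provided by quantum representations~\cite{KS}.

For the punctured torus and $G=\UU(1)$, Theorem~\ref{thm:A} is Furstenberg's stiffness theorem for $\SL_2(\Z)$ acting on $\R^2/\Z^2$~\cite{Fu98}.
On tori, much more is known since the work of Bourgain, Furman, Lindenstrauss and Mozes~\cite{BFLM} and of Benoist and Quint~\cite{BQ}.
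For non-abelian groups, the closest results concern relative character varieties of real dimension $2$, with $G=\SU(2)$: see Chung~\cite{Chung}
and Cantat, Dupont and Martin-Baillon~\cite{CDM24}, whose work rests on the theorem of Brown and Rodriguez Hertz for surface diffeomorphisms~\cite{BRH}.
In higher dimension, Brown, Eskin, Filip and Rodriguez Hertz~\cite{BEFRH} deduce invariance from uniform expansion hypotheses (see also~\cite{BZ}).
To our knowledge these hypotheses have not been established for general character varieties, and we do not need them.

\subsection{The Teichm\"uller flow and algebraic families}
Theorem~\ref{thm:A} is derived from an invariance principle which has two other forms, involving no choice of random walk.
Let $P\subset\SL_2(\R)$ be the group of upper triangular matrices with positive diagonal.

Assume first that $\Sigma$ is closed, and let $\widetilde{\mathcal H}$ be a stratum of marked translation surfaces of area $1$ modelled on $\Sigma$. The space
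\[
\Mod(\Sigma)\backslash\big(\widetilde{\mathcal H}\times\chi(\pi_1(\Sigma);G)\big)
\]
parametrizes translation surfaces with a flat $G$-bundle, and $\SL_2(\R)$ acts on it through the first factor.
Spaces of this type were studied by Forni and Goldman~\cite{FG}.

\begin{mthm}\label{thm:B}
On this space, every $P$-invariant probability measure is $\SL_2(\R)$-invariant.
\end{mthm}

For the trivial group $G$, this is part of the theorem of Eskin and Mirzakhani~\cite{EM}, which we use to control the projection of the measure to the stratum.

Next, let $B=\Lambda\backslash\Hyp$ be a smooth algebraic curve uniformized by the hyperbolic plane, so that $\Lambda$ is a lattice in $\PSL_2(\R)$.
Consider a family $Y\to B$ of one of the following types.
\begin{enumerate}[\rm (i)]
\item $Y$ is the complement of finitely many disjoint sections in a smooth projective family of connected curves, and its fibers are hyperbolic.
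\item $B$ is compact and $Y\to B$ is smooth and projective, with connected fibers of any dimension.
\end{enumerate}
If $\pi$ is the fundamental group of a fiber, the monodromy $\Lambda\to\Out(\pi)$ makes $\Lambda$ act on $\chi(\pi;G)$.

\begin{mthm}\label{thm:C}
In both cases, every $\Lambda$-equivariant Lebesgue measurable map $\partial\Hyp\to\Prob(\chi(\pi;G))$ is almost everywhere constant.
In particular, the monodromy action on $\chi(\pi;G)$ is stiff.
\end{mthm}

Dehn twists play no role here. For instance, Theorem~\ref{thm:C} applies to Kodaira fibrations.

\subsection{Convexity}
The argument has three steps. If a stationary measure is not invariant, each step of the walk lowers its entropy at small scales by a definite amount, on average.
That entropy depends on the norm used to measure distances, and we show that, once averaged over the scales, it is a {\emph{geodesically convex}} function of the norm
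(Theorem~\ref{thm:convex}). Finally, the Hodge norm on the tangent space of the character variety depends {\emph{harmonically}} on the complex structure.
A convex function of a harmonic map is subharmonic, so the entropy cannot decrease on average.

The ingredients have precedents. Ledrappier~\cite{Led} compared the entropy of stationary measures with their contraction rates.
Averages of entropy over scales are central in the work of Hochman~\cite{Ho} and Varj\'u~\cite{Va}, and Kittle and Kogler~\cite{KK} relate them to conditional variances.
In the work of B\'enard and He~\cite{BH}, subcritical projection inequalities serve a purpose comparable to that of our convexity.
The two differentiation formulas behind Theorem~\ref{thm:convex} come from information theory~\cite{GSV,PP}.
The subharmonicity of Hodge norms along Teichm\"uller disks goes back to Kontsevich and Forni~\cite{Forni}.

Let us also say what is not proved. We do not treat an arbitrary generating measure $\nu$. We do not classify the invariant measures, apart from
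Corollary~\ref{cor:su2}. And although the results cover $\Out(\F_2)$, and the subgroups of $\Out(\F_n)$ that come from punctured surfaces,
they do not cover the whole group $\Out(\F_n)$ for $n\geq3$.

\section{Entropy and Gaussian noise}

We write $\Ent$ for the Shannon entropy and $I(\cdot\,;\cdot)$ for the mutual information.

\subsection{Convexity}
Let $E$ be a real vector space of finite dimension, and let $\cQ(E)$ be the symmetric space of inner products on $E$.
The geodesics through $Q$ are the curves $\sigma\mapsto Q(e^{2\sigma A}\cdot,\cdot)$, where $A$ is self-adjoint for $Q$.
We normalize the metric so that their speed is $(\tr A^2)^{1/2}$.

Let $\xi$ be a bounded random vector in $E$. For $Q\in\cQ(E)$, let $Z_Q$ be a standard Gaussian vector of $(E,Q)$, independent of $\xi$. For $T>0$, set
\[
\cI_\xi(Q)=I(\xi\,;\xi+Z_Q),\qquad J_{\xi,T}(Q)=\frac1T\int_0^T\cI_\xi(e^{2t}Q)\,dt .
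\]
These functions are smooth because $\xi$ is bounded. One should think of $\cI_\xi(e^{2t}Q)$ as the entropy of $\xi$ at scale $e^{-t}$ for the norm defined by $Q$.

\begin{thm}\label{thm:convex}
Along every geodesic of $\cQ(E)$ with unit speed, the second derivative of $J_{\xi,T}$ is at least $-1/T$.
\end{thm}

\begin{proof}
Fix a basis and view inner products as matrices. Let $V_Q$ be the conditional covariance matrix of $\xi$ given $\xi+Z_Q$; it is a random matrix.
For every symmetric matrix $M$,
\begin{equation}\label{eq:derivatives}
\begin{aligned}
\frac{d}{d\varepsilon}\Big\vert_{0}\cI_\xi(Q+\varepsilon M)&=\frac12\,\tr\big(M\,\E[V_Q]\big),\\
\frac{d}{d\varepsilon}\Big\vert_{0}\E[V_{Q+\varepsilon M}]&=-\E[V_QMV_Q].
\end{aligned}
\end{equation}
These identities are standard (see~\cite{GSV,PP}); let us recall why they hold. Both sides are linear in $M$, so we may assume $M\geq0$.
Replacing $Q$ by $Q+\varepsilon M$ then amounts to making an additional observation $(\varepsilon M)^{1/2}\xi+Z'$, with an independent standard Gaussian $Z'$.
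Conditionally on the first observation, and to first order in $\varepsilon$, the second one carries the information $\frac\varepsilon2\tr(MV_Q)$.
It moves the conditional mean by $\varepsilon^{1/2}V_QM^{1/2}Z'$ to leading order, so it lowers the expected covariance by $\varepsilon V_QMV_Q$.

We compute at the point $Q=\Id$, along the geodesic $e^{2\sigma A}$ with $\tr A^2=1$. Set $W_t=e^{2t}V_{e^{2t}\Id}$. From~\eqref{eq:derivatives} we get
\begin{align}
\frac{d^2}{d\sigma^2}\Big\vert_{0}\cI_\xi(e^{2t}e^{2\sigma A})&=2\,\E\,\tr(A^2W_t)-2\,\E\,\tr(AW_tAW_t),\label{eq:second}\\
\frac{d}{dt}\E[W_t]&=2\,\E[W_t]-2\,\E[W_t^2].\label{eq:scale}
\end{align}
By the Cauchy--Schwarz inequality, $\tr(AW_tAW_t)\leq\tr(A^2W_t^2)$. Hence~\eqref{eq:second} is bounded from below by $\frac{d}{dt}\tr(A^2\,\E[W_t])$.
Moreover $0\leq\E[W_t]\leq\Id$, because the conditional mean estimates $\xi$ at least as well as the observation itself does.
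Integrating over $t\in[0,T]$ and dividing by $T$, we obtain the lower bound $-\tr(A^2)/T$.
\end{proof}

\begin{cor}\label{cor:mean}
Let $f\colon\Hyp\to\cQ(E)$ be a smooth harmonic map. Let $p$ be a compactly supported probability measure on $\Hyp$, invariant under the rotations around a point $o$. Then
\[
\liminf_{T\to\infty}\int\big(J_{\xi,T}(f(z))-J_{\xi,T}(f(o))\big)\,dp(z)\geq0 .
\]
\end{cor}

\begin{proof}
Since $f$ is harmonic, $\Delta(J_{\xi,T}\circ f)$ is the trace of the pull-back of the Hessian of $J_{\xi,T}$. It is therefore at least $-\Vert df\Vert^2/T$.
Take a ball centered at $o$ that contains the support of $p$, and let $M$ bound $\Vert df\Vert^2$ on it.
The function $w=\cosh d(o,\cdot)$ satisfies $\Delta w\geq1$, so $J_{\xi,T}\circ f+Mw/T$ is subharmonic on this ball. The mean value inequality concludes the proof.
\end{proof}

\subsection{Comparison with cubes}

\begin{lem}\label{lem:cubes}
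Let $\lfloor\xi\rfloor$ be the vector of integer parts of the coordinates of $\xi$ in a $Q$-orthonormal basis.
Then $\vert\cI_\xi(Q)-\Ent(\lfloor\xi\rfloor)\vert$ is bounded by a constant that depends only on $\dim E$.
\end{lem}

\begin{proof}
With $\eta=\xi+Z_Q$, we have
\[
\cI_\xi(Q)=\Ent(\lfloor\xi\rfloor)-\Ent(\lfloor\xi\rfloor\mid\eta)+I(\xi\,;\eta\mid\lfloor\xi\rfloor).
\]
The last term is at most $\frac12\dim(E)\log2$, because given $\lfloor\xi\rfloor$ each coordinate of $\xi$ has variance at most $1$.
The middle entropy is at most $\Ent(\lfloor\eta\rfloor-\lfloor\xi\rfloor)$, which is the entropy of an integer vector with bounded second moment.
\end{proof}

\section{Character varieties}

\subsection{Distances and norms}\label{par:distances}
Fix generators $a_1,\ldots,a_n$ of $\pi$, a finite list $\gamma_1,\ldots,\gamma_r$ of elements of $\pi$, possibly empty, and conjugacy classes
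$\mathcal C_1,\ldots,\mathcal C_r$ of $G$. For a surface, the $\gamma_j$ will be the loops around the punctures. Set
\[
R=\{\rho\in\Hom(\pi;G)\;;\;\rho(\gamma_j)\in\mathcal C_j\text{ for all }j\},\qquad X=R/G .
\]
From now on we only consider outer automorphisms that fix the conjugacy class of each $\gamma_j$; they act on $X$.
In this section and the next, the letter $C$ denotes constants that depend only on the data just fixed, unless otherwise specified.

Choose an $\Ad$-invariant inner product on the Lie algebra $\g$. Let $d_G$ be the associated bi-invariant distance on $G$, truncated at $1$. We endow $X$ with the distance
\[
d([\rho],[\rho'])=\min_{g\in G}\max_i\,d_G\big(g\rho(a_i)g^{-1},\rho'(a_i)\big).
\]
It is doubling, since $X$ is the quotient of a subset of $G^n$ by a group of isometries.

For $\rho\in R$, let $Z^1_\rho$ be the space of cocycles $c\colon\pi\to\g$ for $\Ad\circ\rho$ such that each $c(\gamma_j)$ lies in the image of $\Id-\Ad\rho(\gamma_j)$.
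It contains the space $B^1_\rho$ of coboundaries, and we set $H_\rho=Z^1_\rho/B^1_\rho$. Each $\varphi\in\Out(\pi)$ defines a norm on $H_\rho$:
\[
\Vert c\Vert_\varphi=\min_{b\in B^1_\rho}\max_i\,\big\vert(c+b)(\varphi^{-1}(a_i))\big\vert .
\]
It does not depend on the automorphism chosen to represent $\varphi$. We write $\Vert c\Vert$ when $\varphi=1$, so that $\Vert c\Vert_\varphi=\Vert c\circ\varphi^{-1}\Vert$.

Let $\vert\varphi\vert\geq1$ be the least integer such that both $\varphi$ and $\varphi^{-1}$ have a representative mapping every $a_i$ to a word of length at most $\vert\varphi\vert$.
Then $\varphi$ acts on $X$ by a $\vert\varphi\vert$-bi-Lipschitz homeomorphism, and the norms $\Vert\cdot\Vert_\varphi$ and $\Vert\cdot\Vert$ agree up to a factor $\vert\varphi\vert$.

\subsection{Charts}
The space $X$ is singular. We partition it according to the conjugacy class of the stabilizer of $\rho$ in $G$.
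This gives countably many Borel subsets, which we call the {\bf{orbit types}}.

\begin{lem}\label{lem:chart}
Let $\rho\in R$ and let $F$ be a finite subset of $\Out(\pi)$. There are a neighborhood $W$ of $[\rho]$ in its orbit type and a bounded continuous map $\psi\colon W\to H_\rho$ such that
\[
\tfrac12\,\Vert\psi(x)-\psi(x')\Vert_\varphi\leq d(\varphi x,\varphi x')\leq2\,\Vert\psi(x)-\psi(x')\Vert_\varphi
\]
for all $x,x'\in W$ and all $\varphi\in F\cup\{1\}$.
\end{lem}

\begin{proof}
Let $L\subset G$ be the stabilizer of $\rho$, with Lie algebra $\mathfrak l$. We parametrize a neighborhood of $\rho$ in $G^n$ by
$v\mapsto\rho_v=(\exp(v_i)\rho(a_i))_i$, for $v\in\g^n$, and we embed $Z^1_\rho$ in $\g^n$ by evaluation on the $a_i$.
Then $B^1_\rho$ is the tangent space to the $G$-orbit of $\rho$. Let $N$ be its orthogonal complement in $\g^n$.

By the slice theorem, every $x\in X$ close to $[\rho]$ is represented by some $\rho_v$ with $v\in N$ small. This vector is unique up to the action of $L$,
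and the stabilizer of $\rho_v$ is contained in $L$. A compact Lie group is not conjugate to one of its proper subgroups.
So, if $x$ has the orbit type of $[\rho]$, then $L$ fixes $v$, and $v=v(x)$ is unique.
We define $\psi(x)$ to be the class of the orthogonal projection of $v(x)$ on $Z^1_\rho$.

Let $x$ and $x'$ tend to $[\rho]$ in the orbit type, and set $v=v(x)$, $v'=v(x')$.
Near $\rho$, the set $R$ is the zero set of a smooth map whose differential at $\rho$ has kernel $Z^1_\rho$. Hence
\[
v-v'=c+o(\vert v-v'\vert),
\]
where $c\in Z^1_\rho\cap N$ represents $\psi(x)-\psi(x')$.

Fix $\varphi$, and words $b_i$ representing the elements $\varphi^{-1}(a_i)$. We have
\[
d(\varphi x,\varphi x')=\min_{g\in G}\max_i\,d_G\big(g\rho_v(b_i)g^{-1},\rho_{v'}(b_i)\big).
\]
As the $b_i$ generate $\pi$, the distance from a minimizing element $g$ to $L$ tends to $0$. As $L$ fixes $\rho_v$, we may take $g=\exp(u)$ with $u\in\mathfrak l^\perp$ small.
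Denote by $\partial u$ the coboundary $a\mapsto u-\Ad\rho(a)u$. A first order expansion gives
\[
\max_i\,d_G\big(e^u\rho_v(b_i)e^{-u},\rho_{v'}(b_i)\big)=\max_i\vert(c+\partial u)(b_i)\vert+o(\vert u\vert+\vert c\vert).
\]
The linear map $(u,c)\mapsto((c+\partial u)(b_i))_i$ is injective on $\mathfrak l^\perp\times(Z^1_\rho\cap N)$, so the error is negligible compared to the main term.
Minimizing over $u$, we find $d(\varphi x,\varphi x')=(1+o(1))\Vert c\Vert_\varphi$. Since $F$ is finite, a small enough neighborhood $W$ works.
\end{proof}

\subsection{Entropy at small scales}
For each integer $t\geq0$, choose a maximal $e^{-t}$-separated subset of $X$, and a Borel partition $\cP_t$ obtained by assigning every point to a nearest point of this subset.
For real $t\geq 0$, set $\cP_t=\cP_{\lfloor t\rfloor}$. The atoms of $\cP_t$ have diameter at most $Ce^{-t}$.
By the doubling property, a set of diameter at most $\lambda e^{-t}$, with $\lambda\geq1$, meets at most $(C\lambda)^C$ atoms.

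\begin{lem}\label{lem:compare}
Let $\mu\in\Prob(X)$, $\varphi\in\Out(\pi)$ and $t\geq0$.
\begin{enumerate}[\rm (1)]
\item $\vert\Ent(\mu,\varphi^{-1}\cP_t)-\Ent(\mu,\cP_t)\vert\leq C(1+\log\vert\varphi\vert)$.
\item Suppose that $\mu$ is carried by a Borel set $W$, that $Q\in\cQ(H_\rho)$, and that $\psi\colon W\to H_\rho$ is $\lambda$-bi-Lipschitz
from the distance $d(\varphi\,\cdot,\varphi\,\cdot)$ to the norm of $Q$. If $\xi$ has law $\psi_*\mu$, then
\[
\vert\Ent(\mu,\varphi^{-1}\cP_t)-\cI_\xi(e^{2t}Q)\vert\leq C(1+\log\lambda).
\]
\end{enumerate}
\end{lem}

\begin{proof}
If every atom of each of two partitions meets at most $M$ atoms of the other, their entropies differ by at most $\log M$.
This gives~(1). It also compares $\varphi^{-1}\cP_t$, on $W$, with the pull-back by $\psi$ of a partition into $Q$-cubes of side $e^{-t}$.
Assertion~(2) then follows from Lemma~\ref{lem:cubes}, because $\dim H_\rho\leq n\dim G$.
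\end{proof}

\subsection{Hodge norms}\label{par:hodge}
Suppose that $\pi$ is identified with the fundamental group of a complex manifold $M$ of one of two kinds:
a hyperbolic Riemann surface of finite type, the $\gamma_j$ being the loops around its punctures, or a compact K\"ahler manifold, with $r=0$.
Each $\rho\in R$ defines an orthogonal local system $\g_\rho$ on $M$. The {\bf{Hodge norm}} $\Vert c\Vert_M$ of a class $c\in H_\rho$ is the least $L^2$-norm
of a closed $\g_\rho$-valued $1$-form that represents $c$. It is reached by the harmonic representative, and it comes from an inner product.

We use the following classical theorem. See Zucker~\cite{Zu} for punctured curves, and~\cite[\S4]{LL} for an account of unitary coefficients in families.

\begin{thm}[Hodge theory]\label{thm:hodge}
Let $(M_z)$ be a holomorphic family over a disk, either of punctured curves, or of projective manifolds endowed with K\"ahler metrics in the class of a relatively ample line bundle.
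Fix $\rho\in R$. Then $H_\rho$ carries a symplectic form that does not depend on $z$, and a Hodge structure of weight one polarized by this form, whose $(1,0)$-part depends holomorphically on $z$.
The associated norm is $\Vert\cdot\Vert_{M_z}$.
\end{thm}

In other words, $z\mapsto\Vert\cdot\Vert^2_{M_z}$ is a holomorphic map to a Siegel space. This space is totally geodesic in $\cQ(H_\rho)$,
and holomorphic maps between K\"ahler manifolds are harmonic. Thus
\begin{equation}\label{eq:harmonic}
z\mapsto\Vert\cdot\Vert_{M_z}^2\quad\text{is a harmonic map to }\cQ(H_\rho).
\end{equation}

\begin{lem}\label{lem:hodge_word}
There is a constant $C_M$ such that $C_M^{-1}\Vert c\Vert\leq\Vert c\Vert_M\leq C_M\Vert c\Vert$ for all $\rho\in R$ and $c\in H_\rho$.
\end{lem}

\begin{proof}
In a flat orthonormal frame, the components of the harmonic representative are ordinary harmonic forms.
So, on a compact set containing loops that represent the $a_i$, its size is bounded by a multiple of its $L^2$-norm, independently of $\rho$.
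Integrating along these loops gives the first inequality.

Conversely, a cocycle $c$ defines a flat affine bundle, and the covariant derivative of any section of this bundle represents $c$.
Gluing flat local sections with a fixed partition of unity, we get a section whose derivative is bounded by a multiple of $\max_i\vert c(a_i)\vert$.
Near the $j$-th puncture we use the flat section given by a solution of $(\Id-\Ad\rho(\gamma_j))v=c(\gamma_j)$.
One can take $\vert v\vert\leq C\vert c(\gamma_j)\vert$, because $\rho(\gamma_j)$ stays in the fixed class $\mathcal C_j$. This gives the second inequality.
\end{proof}

For a surface $\Sigma$, let $\cT$ be the Teichm\"uller space, $d_\cT$ the Teichm\"uller distance, and $\tau_0\in\cT$ a base point.
A $\kappa$-quasiconformal map changes the squared $L^2$-norm of $1$-forms by a factor at most $\kappa$. Hence
\begin{equation}\label{eq:qc}
\Vert c\Vert_\tau\leq e^{d_\cT(\tau,\tau')}\Vert c\Vert_{\tau'}\qquad(\tau,\tau'\in\cT).
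\end{equation}

\begin{lem}\label{lem:word_teich}
For $\varphi\in\Mod(\Sigma)$, we have $\log\vert\varphi\vert\leq C(1+d_\cT(\tau_0,\varphi\tau_0))$, where $C$ also depends on $\tau_0$.
\end{lem}

\begin{proof}
Set $\kappa=\exp(2d_\cT(\tau_0,\varphi\tau_0))$. By symmetry, it suffices to find a representative of $\varphi$ that maps the $a_i$ to words of length at most $C\kappa$.
This does not depend on the choice of generators.

If $\Sigma$ is closed, lift a $\kappa$-quasiconformal representative to a map $f$ of $\Hyp$. It satisfies $d(fx,fy)\leq\kappa(d(x,y)+\log4)$ by~\cite[Theorem~11.2]{Vu}.
So all the $\varphi(a_i)$ move one common point by at most $C\kappa$. We conclude by cocompactness, after a conjugation.

If $\Sigma$ has punctures, take for the $a_i$ the petals of an embedded rose onto which $\Sigma$ retracts.
Each $a_i$ is a simple closed curve, and so is one of $a_ia_j$, $a_ia_j^{-1}$ when $i\neq j$.
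The map $\varphi$ fixes the peripheral classes, and it multiplies the hyperbolic length of the other curves by at most $\kappa$, by Wolpert's lemma~\cite[Lemma~12.5]{FM}.
Simple closed geodesics stay in a fixed compact set. Therefore the images of our curves have translation length at most $C\kappa$ in the Cayley tree.
When two isometries $b$, $b'$ of a tree have axes at distance $D$, both $bb'$ and $bb'^{-1}$ have translation length at least $2D$.
So the axes of the $\varphi(a_i)$ are pairwise at distance at most $C\kappa$, and by Helly's property some vertex is within distance $C\kappa$ of all of them.
This vertex is moved by at most $C\kappa$ by each $\varphi(a_i)$, after enlarging $C$.
\end{proof}

\section{An invariance theorem}

\subsection{Harmonic cocycles}
Set $S=\SL_2(\R)$ and $K=\SO(2)$, and identify $K\backslash S$ with $\Hyp$. Let $\Omega$ be a standard Borel $S$-space with an invariant probability measure $m$,
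and let $\alpha\colon S\times\Omega\to\Out(\pi)$ be a Borel cocycle. Then $S$ acts on $\Omega\times X$ by
\[
s(q,x)=(sq,\alpha(s,q)x).
\]
We say that $\alpha$ is {\bf{harmonic}} if there is a Borel function $u\geq0$ on $\Omega$ such that the following two conditions hold.
\begin{enumerate}[\rm (H1)]
\item For all $q\in\Omega$ and $\rho\in R$, there is a smooth harmonic map $f_{q,\rho}\colon K\backslash S\to\cQ(H_\rho)$ such that, for every $s\in S$,
the norm of $f_{q,\rho}(Ks)$ and the norm $\Vert\cdot\Vert_{\alpha(s,q)}$ agree up to a factor $e^{u(sq)}$.
\item The function $u$ is $m$-integrable, and $\log\vert\alpha(s,q)\vert$ is integrable for $p\otimes m$ whenever $p$ is a compactly supported probability measure on $S$.
\end{enumerate}

\begin{thm}\label{thm:invariance}
Let $\alpha$ be a harmonic cocycle. Let $p$ be a $K$-bi-invariant probability measure on $S$ that has a compactly supported density.
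Every $p$-stationary probability measure on $\Omega\times X$ that projects to $m$ is $S$-invariant.
\end{thm}

\subsection{Entropy does not decrease}
For $\mu\in\Prob(X)$, $q\in\Omega$, and a probability measure $p$ on $S$, set
\[
D_T(\mu,q,p)=\frac1T\int_0^T\!\!\int_S\Big(\Ent(\mu,\alpha(s,q)^{-1}\cP_t)-\Ent(\mu,\cP_t)\Big)\,dp(s)\,dt .
\]
The point of the next statement is that $C$ depends neither on $\mu$ nor on $p$.

\begin{pro}\label{pro:key}
Let $p$ be $K$-bi-invariant and compactly supported, and let $q$ be a point such that $\log\vert\alpha(s,q)\vert$ and $u(sq)$ are $p$-integrable. For every $\mu\in\Prob(X)$,
\[
\liminf_{T\to\infty}D_T(\mu,q,p)\geq-C\Big(1+u(q)+\int u(sq)\,dp(s)\Big).
\]
\end{pro}

\begin{proof}
Write $\varphi_s=\alpha(s,q)$, and choose a finite set $F\subset\Out(\pi)$ containing $1$ such that
\begin{equation}\label{eq:F}
\int_{\{s\;;\;\varphi_s\notin F\}}\log\vert\varphi_s\vert\,dp(s)\leq1 .
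\end{equation}

\vspace{0.1cm}
{\textit{Step 1.--}} {\textit{Reduction to a chart.}}
By the Lindel\"of property, countably many of the sets $W$ given by Lemma~\ref{lem:chart} cover $X$. Hence there is a finite Borel partition $X=W_0\sqcup W_1\sqcup\cdots\sqcup W_l$
such that each $W_j$ with $j\geq1$ lies in one of these sets, and
\begin{equation}\label{eq:W0}
\mu(W_0)\int(1+\log\vert\varphi_s\vert)\,dp(s)\leq1 .
\end{equation}
We discard the null pieces, and let $\mu_j$ be the normalized restriction of $\mu$ to $W_j$. For any finite partition $\cP$, the quantity
\[
\Ent(\mu,\cP)-\sum_j\mu(W_j)\,\Ent(\mu_j,\cP)
\]
is the mutual information between the index $j$ and the atom of $\cP$. It lies between $0$ and the entropy of the index, and it converges to that entropy when the mesh of $\cP$ tends to $0$.
We apply this to $\cP_t$ and to $\varphi_s^{-1}\cP_t$. By dominated convergence,
\[
D_T(\mu,q,p)=\sum_j\mu(W_j)\,D_T(\mu_j,q,p)+o(1)\qquad(T\to\infty).
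\]
The term $j=0$ is at least $-C$, by Lemma~\ref{lem:compare}\,(1) and~\eqref{eq:W0}.
So we may assume that $\mu$ is carried by the domain $W$ of a chart $\psi\colon W\to H_\rho$ given by Lemma~\ref{lem:chart} for the set $F$.

\vspace{0.1cm}
{\textit{Step 2.--}} {\textit{Comparison with the Gaussian entropy.}}
Let $\xi$ have law $\psi_*\mu$, and set $Q_s=f_{q,\rho}(Ks)$. We view $\psi$ as a map from the distance $d(\varphi_s\cdot,\varphi_s\cdot)$ to the norm of $Q_s$.
If $\varphi_s\in F$, it is $2e^{u(sq)}$-bi-Lipschitz, by Lemma~\ref{lem:chart} and~(H1).
For any $s$, it is $2\vert\varphi_s\vert^2e^{u(sq)}$-bi-Lipschitz, as one sees by passing through $d$ and $\Vert\cdot\Vert$. Lemma~\ref{lem:compare}\,(2) gives
\[
\big\vert\Ent(\mu,\varphi_s^{-1}\cP_t)-\cI_\xi(e^{2t}Q_s)\big\vert\leq C\big(1+u(sq)+\mathbf 1_{\varphi_s\notin F}\log\vert\varphi_s\vert\big)
\]
for all $s$ and $t$. We use this for a general $s$ and for the neutral element $e$, for which $\varphi_e=1$. With~\eqref{eq:F}, we obtain
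\begin{align*}
D_T(\mu,q,p)\geq{}&\int\big(J_{\xi,T}(Q_s)-J_{\xi,T}(Q_e)\big)\,dp(s)\\
&-C\Big(1+u(q)+\int u(sq)\,dp(s)\Big).
\end{align*}
The image of $p$ in $K\backslash S$ is invariant under the rotations around the point $K$, and $f_{q,\rho}$ is harmonic.
By Corollary~\ref{cor:mean}, the lower limit of the first integral is non-negative.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:invariance}}
Let $\hat\mu=\int\delta_q\otimes\mu_q\,dm(q)$ be $p$-stationary. Let $z_0$ have law $\hat\mu$, let $s_1,s_2,\ldots$ have law $p$, all independent, and set $z_k=s_k\cdots s_1z_0$.
Each $z_k=(q_k,x_k)$ has law $\hat\mu$. The Furstenberg entropy of $\hat\mu$ is
\[
h=I(s_1\,;z_1)\in[0,\infty].
\]
It suffices to prove that $h=0$. Indeed, $s_1$ and $z_1$ are then independent, which means that $s_*\hat\mu=\hat\mu$ for $p$-almost every $s$.
The stabilizer of $\hat\mu$ is then a subgroup of positive Haar measure, hence it is $S$.

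\vspace{0.1cm}
{\textit{Step 1.--}} {\textit{Additivity.}}
Fix $k$ and set $s=s_k\cdots s_1$; its law is $p^{*k}$. Given $s_{j+1},\ldots,s_k$, the points $z_k$ and $z_j$ determine each other, and $(s_j,z_j)$ is independent of these later steps.
By the chain rule,
\[
I(s_1,\ldots,s_k\,;z_k)=\sum_{j=1}^kI(s_j\,;z_j)=kh .
\]
The conditional law of $z_k$ given the steps depends only on their product, so $I(s\,;z_k)=kh$.

\vspace{0.1cm}
{\textit{Step 2.--}} {\textit{Discretization.}}
Let $\cP_t(x_k)$ be the atom of $\cP_t$ that contains $x_k$, and set $h_t=I(s\,;q_k,\cP_t(x_k))$.
The mesh of $\cP_t$ tends to $0$ and mutual information is lower semicontinuous for weak convergence. Therefore
\begin{equation}\label{eq:liminf}
\liminf_{t\to\infty}h_t\geq kh .
\end{equation}
Since $m$ is invariant, $q_k$ has law $m$ and is independent of $s$. Given $q_k$, the law of $x_k$ is $\mu_{q_k}$.
Given $q_k$ and $s$, it is $\alpha(s,q_0)_*\mu_{q_0}$, where $q_0=s^{-1}q_k$. Consequently,
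\[
h_t=\int\Ent(\mu_q,\cP_t)\,dm(q)-\iint\Ent(\mu_q,\alpha(s,q)^{-1}\cP_t)\,dp^{*k}(s)\,dm(q),
\]
and
\begin{equation}\label{eq:average}
\frac1T\int_0^Th_t\,dt=-\int D_T(\mu_q,q,p^{*k})\,dm(q).
\end{equation}

\vspace{0.1cm}
{\textit{Step 3.--}} {\textit{Conclusion.}}
By Lemma~\ref{lem:compare}\,(1) and~(H2), the functions $q\mapsto\vert D_T(\mu_q,q,p^{*k})\vert$ are bounded by an integrable function that does not depend on $T$.
Proposition~\ref{pro:key} applies to $p^{*k}$ for almost every $q$. Fatou's lemma and the invariance of $m$ give
\[
\liminf_{T\to\infty}\int D_T(\mu_q,q,p^{*k})\,dm(q)\geq-C\Big(1+2\int u\,dm\Big).
\]
With~\eqref{eq:liminf} and~\eqref{eq:average}, this shows that $kh\leq C(1+2\int u\,dm)$ for every $k$. Hence $h=0$. \qed

\section{Dynamics}

We now prove the three theorems of the introduction.

\subsection{Geometric cocycles}\label{par:geometric}
In each case, we are given a locally compact $S$-space $\widetilde\Omega$ with a commuting free and proper action of a countable group $\Gamma$, a homomorphism $\Gamma\to\Out(\pi)$,
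and an $S$-invariant probability measure $m$ on $\Omega=\Gamma\backslash\widetilde\Omega$.
Each point $\tilde q\in\widetilde\Omega$ determines, equivariantly, a marked complex manifold $M(\tilde q)$.
\begin{itemize}
\item For Theorem~\ref{thm:B}, $\widetilde\Omega=\widetilde{\mathcal H}$, the group $\Gamma$ is a torsion-free normal subgroup of finite index in $\Mod(\Sigma)$,
the measure $m$ is any invariant probability measure, and $M(\tilde q)$ is the underlying Riemann surface.
\item For Theorem~\ref{thm:C}, $\widetilde\Omega=\PSL_2(\R)$ with the action $s\cdot\tilde q=\tilde qs^{-1}$, the group $\Gamma$ is $\Lambda$ acting on the left,
the measure $m$ is the Haar measure, and $M(\tilde q)$ is the fiber of the family over the point $\tilde q\cdot o$, where $o\in\Hyp$ is the fixed point of $K$.
\end{itemize}
In both cases, $M(s\tilde q)$ depends only on $Ks$, and these manifolds form a holomorphic family over $K\backslash S$, for a suitable orientation of this plane. Set
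\[
\cX=\Gamma\backslash(\widetilde\Omega\times X).
\]
A Borel section $\sigma\colon\Omega\to\widetilde\Omega$ identifies $\cX$ with $\Omega\times X$. The action of $S$ is then given by the cocycle $\alpha$ defined by
$\alpha(s,q)\,s\,\sigma(q)=\sigma(sq)$.

\begin{lem}\label{lem:geometric}
The section $\sigma$ can be chosen so that $\alpha$ is harmonic.
\end{lem}

\begin{proof}
Let $f_{q,\rho}(Ks)$ be the Hodge inner product of $M(s\sigma(q))$. This map is harmonic by~\eqref{eq:harmonic}.
By equivariance, the corresponding norm of $c$ is the Hodge norm of $c\circ\alpha(s,q)^{-1}$ on $M(\sigma(sq))$.
So~(H1) holds as soon as the constant of Lemma~\ref{lem:hodge_word} for $M(\sigma(q))$ is at most $e^{u(q)}$, for every $q$.

For a family of type~(ii), $\Omega$ is compact and we choose $\sigma$ with relatively compact image. The manifolds $M(\sigma(q))$ are then uniformly bi-Lipschitz to one of them, so $u$ can be taken constant.
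Moreover $\alpha$ takes finitely many values when $s$ is restricted to a compact set. This proves the lemma in that case.

In the other cases, $M(\tilde q)$ is a point of $\cT$. Set $\delta(q)=d_\cT(\tau_0,M(\sigma(q)))$.
By~\eqref{eq:qc} and Lemma~\ref{lem:hodge_word}, Condition~(H1) holds with $u=\delta+C$.
Holomorphic maps $\Hyp\to\cT$ are uniformly Lipschitz, by Royden's theorem~\cite{Ro}. With Lemma~\ref{lem:word_teich}, this gives
\[
\log\vert\alpha(s,q)\vert\leq C\big(1+\delta(q)+d(K,Ks)+\delta(sq)\big).
\]
It remains to choose $\sigma$ so that $\delta$ is integrable.

For a family of type~(i), we can make $\delta$ at most a constant times $1$ plus the hyperbolic distance to a base point of $B$. This is integrable, because the area of the cusps decays exponentially.

For a stratum, we can make $\delta(q)$ at most $1$ plus the distance to the base point in $\Gamma\backslash\cT$. Let $\ell(q)$ be the length of the shortest saddle connection.
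Every essential closed curve has extremal length at least $\ell(q)^2$, so this distance is at most $C(1+\log^+(1/\ell(q)))$ by Minsky's description of the thin parts~\cite{Min}.
Finally, $1/\ell$ is integrable for every $S$-invariant probability measure, by Eskin and Masur~\cite[\S5]{EMa}.
\end{proof}

\begin{pro}\label{pro:P}
Every $P$-invariant probability measure $\lambda$ on $\cX$ that projects to $m$ is $S$-invariant.
\end{pro}

\begin{proof}
This is Furstenberg's correspondence between $P$-invariant and stationary measures. Set $\hat\mu=\int_Kk_*\lambda\,dk$, and take $p$ as in Theorem~\ref{thm:invariance}.
Since $S=KP$ and $p$ is $K$-bi-invariant, $p*\hat\mu=p*\lambda=\hat\mu$. By Lemma~\ref{lem:geometric} and Theorem~\ref{thm:invariance}, $\hat\mu$ is $S$-invariant.

Let $g_t=\mathrm{diag}(e^t,e^{-t})$. For almost every $k\in K$, we can write $g_tk=k_tb_t$ with $b_t\in P$ and $k_t\in K$ converging to $\Id$ or to $-\Id$ as $t\to+\infty$.
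Each limit occurs for half of the elements $k$. The action on $\cX$ being continuous,
\[
\hat\mu=\lim_{t\to+\infty}(g_t)_*\hat\mu=\tfrac12\big(\lambda+(-\Id)_*\lambda\big).
\]
Thus $\lambda$ has a bounded density with respect to $\hat\mu$. This density is $g_t$-invariant, hence $S$-invariant by Mautner's phenomenon.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}
Here $\Sigma$ is closed and $X=\chi(\pi;G)$. The space of Theorem~\ref{thm:B} is the quotient of $\cX$ by the finite group $\Mod(\Sigma)/\Gamma$, whose action commutes with $S$.
A $P$-invariant probability measure on it lifts to a unique measure $\lambda$ on $\cX$ that is invariant under this finite group and under $P$.
By~\cite[Theorem~1.4]{EM}, every $P$-invariant probability measure on a stratum is $S$-invariant. So the projection $m$ of $\lambda$ to $\Omega$ is $S$-invariant, and Proposition~\ref{pro:P} applies. \qed

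\subsection{Proof of Theorem~\ref{thm:C}}
Let $\zeta\mapsto\mu_\zeta$ be an equivariant map from $\partial\Hyp$ to $\Prob(\chi(\pi;G))$, and let $\infty\in\partial\Hyp$ be the fixed point of $P$. The measure
\[
\int_{\PSL_2(\R)}\delta_{\tilde q}\otimes\mu_{\tilde q\cdot\infty}\,d\tilde q
\]
is invariant under $\Lambda$ and under $P$. It defines a $P$-invariant probability measure $\lambda$ on $\Lambda\backslash(\PSL_2(\R)\times\chi(\pi;G))$ that projects to the Haar measure $m$.

If the fibers have punctures, the conjugacy classes of the $\rho(\gamma_j)$ define an $S$-invariant map on this space, and we disintegrate $\lambda$ along it.
Almost every conditional measure is $P$-invariant and lives on a space $\cX$ as in \S\ref{par:geometric}. It still projects to $m$, because $m$ is ergodic under $P$ by Moore's theorem.
So, with or without punctures, Proposition~\ref{pro:P} shows that $\lambda$ is $S$-invariant.
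This means that $\tilde q\mapsto\mu_{\tilde q\cdot\infty}$ is almost everywhere constant, which is the first assertion.

For the second one, we use the discretization theorem of Furstenberg~\cite{Fu71} (see also Lyons and Sullivan~\cite{LS}):
{\emph{on every lattice $\Lambda\subset\PSL_2(\R)$ there is a probability measure $\nu_\Lambda$ with full support whose Poisson boundary is $\partial\Hyp$, endowed with a measure $\omega$ in the Lebesgue class.}}
If $\mu$ is $\nu_\Lambda$-stationary, the function $\gamma\mapsto\gamma_*\mu$ is harmonic. Hence $\mu=\int\mu_\zeta\,d\omega(\zeta)$ for some equivariant map $\zeta\mapsto\mu_\zeta$.
This map is almost everywhere constant, equal to $\mu$, so $\mu$ is $\Lambda$-invariant. \qed

\subsection{Proof of Theorem~\ref{thm:A}}
It suffices to find a family of type~(i), with fibers homeomorphic to $\Sigma$, whose monodromy $\Lambda\to\Mod(\Sigma)$ is onto.
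Indeed, the image $\nu$ of $\nu_\Lambda$ then has full support, it does not depend on $G$, and Theorem~\ref{thm:C} gives the conclusion.

Let $U$ be the Hilbert scheme of smooth pointed curves of the type of $\Sigma$, embedded by a fixed large power of the logarithmic canonical bundle.
It is a smooth, connected, quasi-projective variety, and it carries a universal family. It is a principal bundle over the moduli stack, under a connected group $\PGL_N(\mathbf C)$.
Therefore the monodromy $\pi_1(U)\to\Mod(\Sigma)$ is onto. By the Lefschetz theorem for quasi-projective varieties~\cite[Part~II, \S5.1]{GM},
a general linear section of dimension one is a smooth connected curve $B\subset U$ such that $\pi_1(B)\to\pi_1(U)$ is onto.
Removing a few points if necessary, we may assume that $B$ is hyperbolic. The restriction of the universal family to $B$ has the required property. \qed

\section{Applications}

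\subsection{Closed invariant subsets}
In the next statement, $(\Gamma,\nu)$ is either $\Mod(\Sigma)$ with the measure of Theorem~\ref{thm:A}, or the group $\Lambda$ of Theorem~\ref{thm:C} with the measure $\nu_\Lambda$.

\begin{cor}\label{cor:closed}
Let $G$ be a compact Lie group.
\begin{enumerate}[\rm (1)]
\item Every non-empty closed $\Gamma$-invariant subset of $\chi(\pi;G)$ carries a $\Gamma$-invariant probability measure.
\item Let $x$ be any point of $\chi(\pi;G)$, and let $\varphi_1,\varphi_2,\ldots$ be independent with law $\nu$. Almost surely, every limit of the measures
$\frac1k\sum_{j=1}^k\delta_{\varphi_j\cdots\varphi_1x}$ is $\Gamma$-invariant.
\end{enumerate}
\end{cor}

\begin{proof}
By Breiman's law of large numbers~\cite{Br}, the limits in~(2) are almost surely $\nu$-stationary. Hence they are invariant. They are carried by the orbit closure of $x$, which gives~(1).
\end{proof}

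In particular, $\chi(\pi;G)$ contains no closed invariant subset on which the action is strongly proximal, other than fixed points.
For example, no invariant subset is equivariantly homeomorphic to the Thurston boundary, when this boundary is infinite.

\subsection{The free group of rank two}
The mapping class group of the punctured torus is the subgroup $\SL_2(\Z)$ of index two in $\Out(\F_2)$. Theorem~\ref{thm:A} therefore contains the following non-abelian version of the theorem of~\cite{Fu98}.

\begin{cor}
There is a probability measure with full support on $\SL_2(\Z)$ for which the action by Nielsen moves on $G^2/G$ is stiff, for every compact Lie group $G$.
\end{cor}

\subsection{A characterization of the symplectic measure}
Let $\Sigma$ be closed and $G=\SU(2)$. The irreducible characters form a connected symplectic manifold of finite volume, which is dense in $\chi(\pi;G)$.
Goldman~\cite{Go} proved that its normalized volume is ergodic under $\Mod(\Sigma)$.
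By a proper algebraic subset of $\chi(\pi;G)$, we mean the zero set of a polynomial in trace functions that does not vanish identically.

\begin{cor}\label{cor:su2}
Let $\nu$ be the measure of Theorem~\ref{thm:A}. The normalized symplectic volume is the only $\nu$-stationary probability measure on $\chi(\pi_1(\Sigma);\SU(2))$ that gives no mass to proper algebraic subsets.
\end{cor}

\begin{proof}
Such a measure $\mu$ is invariant by Theorem~\ref{thm:A}. We then follow Goldman and Xia~\cite{GX}.
For an essential simple closed curve $\gamma$, write $\tr\rho(\gamma)=2\cos\theta_\gamma$ with $\theta_\gamma\in[0,\pi]$.
On the locus where this trace is not $\pm2$, the Hamiltonian flow of $\theta_\gamma$ is a circle action,
and the Dehn twist along $\gamma$ acts on each of its orbits as the rotation of angle $\theta_\gamma$ or $2\theta_\gamma$.
The level sets of $\theta_\gamma$ are proper algebraic subsets, so this rotation has infinite order $\mu$-almost everywhere. Hence $\mu$ is invariant under the circle action.

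By~\cite{GX}, there are finitely many such curves whose trace functions have differentials spanning the cotangent space at every irreducible character.
Thus, on an open set of full measure, $\mu$ is invariant under volume preserving flows whose generators span the tangent space.
On this set it is a locally constant multiple of the volume. We conclude by ergodicity.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BH} T. B\'enard and W. He, \emph{Effective equidistribution of random walks on simple homogeneous spaces}, arXiv:2511.13512.

\bibitem{BZ} T. B\'enard and Z. Zhang, \emph{Rigidity and equidistribution of random walks by diffeomorphisms near the conservative regime}, arXiv:2605.27008.

\bibitem{BQ} Y. Benoist and J.-F. Quint, \emph{Mesures stationnaires et ferm\'es invariants des espaces homog\`enes}, Ann. of Math. 174 (2011), 1111--1162.

\bibitem{BFLM} J. Bourgain, A. Furman, E. Lindenstrauss and S. Mozes, \emph{Stationary measures and equidistribution for orbits of nonabelian semigroups on the torus}, J. Amer. Math. Soc. 24 (2011), 231--280.

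\bibitem{Br} L. Breiman, \emph{The strong law of large numbers for a class of Markov chains}, Ann. Math. Statist. 31 (1960), 801--803.

\bibitem{BEFRH} A. Brown, A. Eskin, S. Filip and F. Rodriguez Hertz, \emph{Measure rigidity for generalized u-Gibbs states and stationary measures via the factorization method}, arXiv:2502.14042.

\bibitem{BRH} A. Brown and F. Rodriguez Hertz, \emph{Measure rigidity for random dynamics on surfaces and related skew products}, J. Amer. Math. Soc. 30 (2017), 1055--1132.

\bibitem{CDM24} S. Cantat, C. Dupont and F. Martin-Baillon, \emph{Dynamics on Markov surfaces: classification of stationary measures}, preprint, 2024.

\bibitem{CDM26} S. Cantat, C. Dupont and F. Martin-Baillon, \emph{Rigidity of the dynamics of $\Aut(\F_n)$ on representations into a compact group}, arXiv:2603.09456.

\bibitem{Chung} P. N. Chung, \emph{Stationary measures and orbit closures of uniformly expanding random dynamical systems on surfaces}, arXiv:2006.03166.

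\bibitem{EMa} A. Eskin and H. Masur, \emph{Asymptotic formulas on flat surfaces}, Ergodic Theory Dynam. Systems 21 (2001), 443--478.

\bibitem{EM} A. Eskin and M. Mirzakhani, \emph{Invariant and stationary measures for the $\SL(2,\R)$ action on moduli space}, Publ. Math. IH\'ES 127 (2018), 95--324.

\bibitem{FM} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem{Forni} G. Forni, \emph{Deviation of ergodic averages for area-preserving flows on surfaces of higher genus}, Ann. of Math. 155 (2002), 1--103.

\bibitem{FG} G. Forni and W. Goldman, \emph{Mixing flows on moduli spaces of flat bundles over surfaces}, in Geometry and Physics, vol.~II, Oxford University Press, 2018.

\bibitem{Fu71} H. Furstenberg, \emph{Random walks and discrete subgroups of Lie groups}, in Advances in Probability and Related Topics, vol.~1, Dekker, 1971, 1--63.

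\bibitem{Fu98} H. Furstenberg, \emph{Stiffness of group actions}, in Lie groups and ergodic theory (Mumbai, 1996), Tata Inst. Fund. Res., 1998, 105--117.

\bibitem{Go} W. Goldman, \emph{Ergodic theory on moduli spaces}, Ann. of Math. 146 (1997), 475--507.

\bibitem{GX} W. Goldman and E. Xia, \emph{Ergodicity of mapping class group actions on $\SU(2)$-character varieties}, in Geometry, rigidity, and group actions, University of Chicago Press, 2011, 591--608.

\bibitem{GM} M. Goresky and R. MacPherson, \emph{Stratified Morse theory}, Springer, 1988.

\bibitem{GSV} D. Guo, S. Shamai and S. Verd\'u, \emph{Mutual information and minimum mean-square error in Gaussian channels}, IEEE Trans. Inform. Theory 51 (2005), 1261--1282.

\bibitem{Ho} M. Hochman, \emph{On self-similar sets with overlaps and inverse theorems for entropy}, Ann. of Math. 180 (2014), 773--822.

\bibitem{KK} S. Kittle and C. Kogler, \emph{On absolute continuity of inhomogeneous and contracting on average self-similar measures}, preprint, 2024.

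\bibitem{KS} T. Koberda and R. Santharoubane, \emph{Quotients of surface groups and homology of finite covers via quantum representations}, Invent. Math. 206 (2016), 269--292.

\bibitem{LL} A. Landesman and D. Litt, \emph{Canonical representations of surface groups}, Ann. of Math. 199 (2024), 823--897.

\bibitem{Led} F. Ledrappier, \emph{Positivity of the exponent for stationary sequences of matrices}, in Lyapunov exponents, Lecture Notes in Math. 1186, Springer, 1986, 56--73.

\bibitem{LS} T. Lyons and D. Sullivan, \emph{Function theory, random paths and covering spaces}, J. Differential Geom. 19 (1984), 299--323.

\bibitem{Min} Y. Minsky, \emph{Extremal length estimates and product regions in Teichm\"uller space}, Duke Math. J. 83 (1996), 249--286.

\bibitem{PP} M. Payar\'o and D. Palomar, \emph{Hessian and concavity of mutual information, differential entropy, and entropy power in linear vector Gaussian channels}, IEEE Trans. Inform. Theory 55 (2009), 3613--3628.

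\bibitem{Ro} H. Royden, \emph{Automorphisms and isometries of Teichm\"uller space}, in Advances in the theory of Riemann surfaces, Ann. of Math. Studies 66, 1971, 369--383.

\bibitem{Va} P. Varj\'u, \emph{Absolute continuity of Bernoulli convolutions for algebraic parameters}, J. Amer. Math. Soc. 32 (2019), 351--397.

\bibitem{Vu} M. Vuorinen, \emph{Conformal geometry and quasiregular mappings}, Lecture Notes in Math. 1319, Springer, 1988.

\bibitem{Zu} S. Zucker, \emph{Hodge theory with degenerating coefficients: $L_2$ cohomology in the Poincar\'e metric}, Ann. of Math. 109 (1979), 415--476.

\end{thebibliography}

\end{document}
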